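\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}

\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\E{{\mathrm E}}
\def\UUU{{\mathcal U}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\qedsymbol}{$\blacksquare$}
\numberwithin{equation}{section}

\begin{document}
\title[Finite dimensional coronas of infinite dimensional groups]{Finite dimensional Higson coronas of infinite dimensional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Dranishnikov and Smith, the sublinear Higson corona $\nu_L(X)$ of a connected cocompact proper metric space has dimension $\asdim_{AN}(X)$, provided that number is finite. We show that the proviso cannot be removed, even for groups:

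\begin{Thm*}
There is a finitely generated group $G$ of infinite asymptotic dimension with $\dim(\nu_L(G))=\dim(\nu(G))=2$. There is also a finitely presented group of infinite asymptotic dimension for which both coronas are finite dimensional.
\end{Thm*}

Among graphs of bounded degree there are such examples with coronas of any dimension $m\ge1$. This answers in the negative a problem of Dranishnikov on the Higson corona $\nu(X)$, and a problem of Brodskiy, Dydak, Higes and Mitra on Lipschitz extensions. Connectedness, on the other hand, is not needed:

\begin{Thm*}
If $X$ is an unbounded cocompact proper metric space and $\asdim_{AN}(X)$ is finite, then $\asdim_{AN}(X)=\dim(\nu_L(X))$.
\end{Thm*}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The starting point of this paper is the following result of \cite{DS} on the sublinear Higson corona $\nu_L(X)$ and the asymptotic Assouad-Nagata dimension.

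\begin{Thm}[Dranishnikov-Smith]\label{DSThm}
The equality $\dim(\nu_L(X))=\asdim_{AN}(X)$ holds for every unbounded connected cocompact proper metric space $X$ with $\asdim_{AN}(X)<\infty$.
\end{Thm}

Here \emph{cocompact} means that the translates of some compact set by isometries cover $X$. Write $|x|$ for the distance from $x$ to a base-point. A function $f$ into $\R^{m+1}$ is \emph{norm-preserving} if $|f(x)|=|x|$, and \emph{asymptotically Lipschitz} if $|f(x)-f(y)|\le a\cdot d(x,y)+b$ for some $a,b$. The left side of the equality above was described in these terms in \cite[Corollary 5.2]{CDSV}.

\begin{Thm}[Cencelj-Dydak-Smrekar-Vavpeti\v c]\label{CDSVThm}
For an unbounded proper metric space $X$, $\dim(\nu_L(X))$ is the least $m\ge0$ for which all norm-preserving asymptotically Lipschitz functions from subsets of $X$ to $\R^{m+1}$ have extensions over $X$ of the same kind.
\end{Thm}

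Those authors deduced Theorem \ref{DSThm} with connectedness weakened to connectedness at some scale. The finiteness assumption remained. It also occurs in two related theorems. For the Higson corona of a proper metric space, $\dim(\nu(X))=\asdim(X)$ whenever $\asdim(X)<\infty$ (\cite{DKU}, \cite{Dr}), and Problem 1 of \cite{Dr} asks if the equality always holds. For spaces of finite Assouad-Nagata dimension, that dimension is at most $m$ exactly when $S^m$ is a Lipschitz extensor \cite{BDHM}, and Problem 4.3 of \cite{BDHM} asks if the same is true of all metric spaces. We know of no earlier solution of either problem.

Our main result shows that all three theorems fail without finiteness.

\begin{Thm}\label{Main}
There are spaces $X$ of each of the following kinds such that $\asdim(X)=\asdim_{AN}(X)=\infty$ and $S^m$ is a Lipschitz extensor of $X$:
\begin{itemize}
\item[a.] for every $m\ge1$, a connected graph of bounded degree with $\dim(\nu_L(X))=\dim(\nu(X))=m$;
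\item[b.] for $m=2$, a finitely generated group with $\dim(\nu_L(X))=\dim(\nu(X))=2$;
\item[c.] for $m=35$, a finitely presented group with $\dim(\nu_L(X))\le35$ and $\dim(\nu(X))\le35$.
\end{itemize}
\end{Thm}

The range in (a) is the largest possible, since a space with $S^0$ as a Lipschitz extensor has Assouad-Nagata dimension $0$ \cite{BDHM}. By (b) and (c), the extension property of Theorem \ref{CDSVThm} defines an invariant of groups that differs from $\asdim_{AN}$. We also remove the connectedness assumption altogether.

\begin{Thm}\label{NoConn}
Suppose $X$ is an unbounded cocompact proper metric space. If $\asdim_{AN}(X)$ is finite, then $\dim(\nu_L(X))=\asdim_{AN}(X)$.
\end{Thm}

The idea behind Theorem \ref{Main} is that a Lipschitz function on an expander is almost constant outside a small set, while small subsets of a random graph are almost forests. Mendel and Naor \cite{MN} used sparsity of small sets to prove nonlinear spectral gaps, and Willett \cite{Wi} used it in index theory. In Section 3 we use it to extend maps to the circle. In Section 4 we place the graphs in a group by Osajda's method \cite{Os} and prove that the extension property survives. The closest earlier result there is Sledd's bound $\asdim_{AN}\le2$ for classical $C'(1/6)$ groups \cite{Sl}, from which we take the use of a geodesic spanning tree. Section 5 contains a Higman embedding theorem that preserves the existence of a sphere which is a Lipschitz extensor. Theorems \ref{Main} and \ref{NoConn} are proved in Section 6.

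\section{Pasting Lipschitz extensions}

Connected graphs are identified with their vertex sets and carry the path metric. Groups carry word metrics. $N(A,r)$ is the closed $r$-neighborhood of $A$. A family of sets is \emph{$r$-disjoint} if points of different members are more than $r$ apart. The \emph{$r$-components} of a set are the classes of points joined by chains in that set with steps at most $r$; they form an $r$-disjoint family. Recall that $\asdim(X)\le n$ if for each $r\ge1$ the space $X$ is covered by $n+1$ families that are $r$-disjoint and of finite mesh. If the mesh can be bounded by $Br$ with $B$ constant, then $\asdim_{AN}(X)\le n$.

We take $S^m$ to be the boundary of the cube $[-1,1]^{m+1}$ with the maximum norm $\|\cdot\|$. It has diameter $2$ and is bi-Lipschitz equivalent to the round sphere. Two facts will be used repeatedly. A $\lambda$-Lipschitz map from a subset of a metric space to the cube has a $\lambda$-Lipschitz extension (apply McShane's theorem to each coordinate). The map $u\mapsto u/\|u\|$ is $4$-Lipschitz on $\{\|u\|\ge1/2\}$.

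\begin{Def}
A metric space $Y$ \emph{has $\E_m(\lambda,\mu)$} if every $\lambda$-Lipschitz map from a subset of $Y$ to $S^m$ extends to a $\mu$-Lipschitz map $Y\to S^m$. We call $S^m$ a \emph{Lipschitz extensor of $Y$ with constant $C\ge1$} if $Y$ has $\E_m(\lambda,C\lambda)$ for all $\lambda>0$.
\end{Def}

These properties pass to subsets. If $Y$ is $1$-discrete (distinct points are at distance at least $1$), then every map $Y\to S^m$ is $2$-Lipschitz, so only small $\lambda$ need be considered.

\begin{Prop}\label{Paste}
Suppose $A$ and $Y$ are subsets of a metric space and $f\colon A\to S^m$ is $\lambda$-Lipschitz.
\begin{itemize}
\item[a.] $f$ has a $4\lambda$-Lipschitz extension over $N(A,\frac1{2\lambda})$. In particular, sets of diameter at most $\frac1{2\lambda}$ have $\E_m(\lambda,4\lambda)$.
\item[b.] If $Y$ has $\E_m(4\lambda,\mu)$ and $\mu\ge4\lambda$, then $f$ has a $\mu$-Lipschitz extension over $A\cup Y$.
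\item[c.] The union of an $r$-disjoint family of sets having $\E_m(\lambda,\mu)$ has $\E_m(\lambda,\max(\mu,2/r))$.
\item[d.] If $S^m$ is a Lipschitz extensor of $Y$ with constant $C$ and $8C\lambda\rho\le1$, then $N(Y,\rho)$ has $\E_m(\lambda,16C\lambda)$.
\end{itemize}
\end{Prop}
\begin{proof}
(a) Extend $f$ to a $\lambda$-Lipschitz map $F$ into the cube and take $F/\|F\|$.

(b) Let $f_1$ be the extension over $A_1=N(A,\frac1{2\lambda})$ given by (a). Extend $f_1|_{A_1\cap Y}$ to a $\mu$-Lipschitz map on $Y$ and paste it with $f$. For $x\in A$ and $y\in Y$, either both points lie in $A_1$ or $2\le4\lambda d(x,y)$.

(c) Extend over each member separately.

(d) Apply (b) with $\mu=4C\lambda$, and then (a).
\end{proof}

The next result is a Lipschitz form of the Urysohn-Menger addition theorem.

\begin{Prop}\label{Add}
Suppose $X=X_1\cup\dots\cup X_k$, each $X_i$ has $\E_{m_i}(16\lambda,\mu)$, and $\mu\ge16\lambda$. Then $X$ has $\E_m(\lambda,8\mu)$, where $m+1=\sum(m_i+1)$. In particular, $\E_m(16\lambda,\mu)$ implies $\E_n(\lambda,8\mu)$ for all $n>m$.
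\end{Prop}
\begin{proof}
Extend a given $\lambda$-Lipschitz $f\colon A\to S^m$ to a $\lambda$-Lipschitz map $F=(F_1,\dots,F_k)$ from $X$ to $\prod[-1,1]^{m_i+1}$. On $A_i=\{\|F_i\|\ge1/2\}$ the map $F_i/\|F_i\|$ is $4\lambda$-Lipschitz. By \ref{Paste}(b) it extends to a $\mu$-Lipschitz $G_i\colon X\to[-1,1]^{m_i+1}$ with $G_i(X_i)\subset S^{m_i}$. So $G=(G_1,\dots,G_k)$ takes values in $S^m$. Put
$$\tau=\min(1,2-2\|F\|),\qquad H=(1-\tau)F+\tau G.$$
Then $H|_A=f$ and $\Lip(H)\le\mu+4\lambda\le2\mu$. On $A_i$ we have $\|H_i\|\ge\|F_i\|\ge1/2$, and outside $\bigcup A_i$ we have $H=G$. Hence $H/\|H\|$ is the required extension. For the last statement take $X_2=\emptyset$.
\end{proof}

\begin{Cor}\label{Colors}
Suppose $B\ge1$ and $X$ is covered by $k$ families, each $r$-disjoint. Suppose each member lies in $N(Y,Br)$ for some $Y\subset X$ that has $S^m$ as a Lipschitz extensor with constant $C$. Put $n=k(m+1)-1$. Then $X$ has $\E_n(\lambda,16/r)$ whenever $128BC\lambda r\le1$.

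If $X$ is $1$-discrete and such covers exist for all $r\ge1$, then $S^n$ is a Lipschitz extensor of $X$ with a constant depending only on $B$ and $C$.
\end{Cor}
\begin{proof}
By \ref{Paste}(d) and (c) the union of each family has $\E_m(16\lambda,2/r)$, so \ref{Add} applies. For the second statement take $r=1/(128BC\lambda)$.
\end{proof}

For families of mesh at most $Br$ one takes the sets $Y$ to be points, $m=0$ and $C=1$. For example, in a rooted tree the $r$-components of the annuli $\{kr\le|x|<(k+1)r\}$ have diameter at most $3r$. Sorting them by the parity of $k$ shows that \emph{$S^1$ is a Lipschitz extensor of all trees with one constant.}

\begin{Prop}\label{Corona}
\begin{itemize}
\item[a.] If $S^m$ is a Lipschitz extensor of a $1$-discrete net in a proper metric space $X$, then $\dim(\nu_L(X))\le m$.
\item[b.] If $S^m$ is a Lipschitz extensor of a connected locally finite graph $X$, then $\dim(\nu(X))\le m$.
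\end{itemize}
\end{Prop}
\begin{proof}
(a) By Corollary 2.5 and Proposition 2.1 of \cite{CDSV}, $X$ has the extension property of Theorem \ref{CDSVThm}.

(b) A bounded function on $X$ extends over the Higson compactification exactly when its variation on edges tends to $0$ at infinity. Let $f$ be a continuous map from a closed subset of $\nu(X)$ to $S^m$. Extend it to a map $F$ from the compactification to the cube. Then $\Lip(F|_{\{|x|\ge r\}})\to0$ as $r\to\infty$, because two points of that set are either at least $r/2$ apart or joined by a geodesic in $\{|x|\ge r/2\}$. Put $A=\{x\in X\mid\|F(x)\|\ge1/2\}$, $f_0=F/\|F\|$ on $A$, and $X_k=\{2^k\le|x|\le2^{k+1}\}$.

For even $k$ choose $g_k\colon X_{k-1}\cup X_k\cup X_{k+1}\to S^m$ agreeing with $f_0$ on $A$, so that $\Lip(g_k)\to0$. For odd $k$ paste $g_{k-1}|_{X_{k-1}}$, $f_0|_{A\cap X_k}$ and $g_{k+1}|_{X_{k+1}}$. The Lipschitz constant of the result tends to $0$, since $d(X_{k-1},X_{k+1})\ge2^k$. Extend it over $X_k$ to a map $g_k$ with $\Lip(g_k)\to0$.

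The maps $g_k|_{X_k}$ define $g\colon X\to S^m$ outside a finite set, and $g$ extends over $\nu(X)$. The domain of $f$ lies in the closure of $A$, so this extension agrees with $f$. Thus all maps from closed subsets of $\nu(X)$ to $S^m$ extend.
\end{proof}

\section{Sparse expanders}

Put $\eta=1/16500$. A finite graph with $N$ vertices is an \emph{$\eta$-expander} if every set $W$ of at most $N/2$ vertices has at least $\eta|W|$ neighbors outside $W$.

\begin{Def}
A \emph{sparse expander} is an $\eta$-expander with $N$ vertices and girth $g<\infty$ such that:
\begin{itemize}
\item[a.] all degrees are at most $1100$, and $N\le100^g$;
\item[b.] for every integer $u\ge10$, every set $W$ of at most $e^{-u}N$ vertices spans at most $(1+10/u)|W|$ edges.
\end{itemize}
\end{Def}

Balls in an $\eta$-expander grow by the factor $1+\eta$ until they contain more than half of the vertices. So sparse expanders are connected, and their diameter is at most a fixed multiple of their girth.

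\begin{Prop}\label{Exist}
There are sparse expanders with arbitrarily many vertices, hence with arbitrarily large girth.
\end{Prop}
\begin{proof}
Take the random graph on $n$ vertices with edge probability $10/n$. Let $1\le k\le e^{-10}n$, $\delta=10/\log(n/k)\le1$ and $l=\lceil(1+\delta)k\rceil$. The probability that some $k$ vertices span $l$ or more edges is at most
$$\binom nk\binom{\binom k2}{l}\Big(\frac{10}n\Big)^l\le\Big(\frac{en}k\Big)^k\Big(\frac{15k}n\Big)^{(1+\delta)k}\le(225e^{-9})^k<30^{-k}.$$
The expected square of a degree is at most $110$, so on average at most $n/10$ edges meet vertices of degree above $1100$. The expected number of cycles of length at most $\frac12\log_{10}n$ is at most $2\sqrt n$. With probability tending to $1$ there are at least $4n$ edges.

Following Erd\H os, delete the edges at vertices of degree above $1100$ and one edge of each of these short cycles. For large $n$, with positive probability we are left with a graph that has at least $3n$ edges, satisfies (a) and (b), and in which each nonempty set $W$ of at most $e^{-10}n$ vertices spans fewer than $2|W|$ edges.

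Theorem 1 of Krivelevich \cite{Kr} says the following. Let $c_1>c_2>1$. Suppose a graph on $n$ vertices has degrees at most $\Delta$ and at least $c_1n$ edges, and each nonempty $W$ with $|W|\le\alpha n$ spans fewer than $c_2|W|$ edges. Then it has an induced subgraph on at least $\alpha n$ vertices with expansion constant $(c_1-c_2)/(\Delta\lceil\log_2(1/\alpha)\rceil)$. In our case that constant is $\eta$, and the subgraph inherits (a) and (b). It has a cycle if $n$ is large, because a tree with $N$ vertices and degrees at most $1100$ has a branch of size between $(N-1)/1100$ and $N/2$ with only one outside neighbor.
\end{proof}

The following is well known for all expanders.

\begin{Prop}\label{Infinite}
A metric space containing uniformly bi-Lipschitz copies of arbitrarily large sparse expanders has infinite asymptotic dimension.
\end{Prop}
\begin{proof}
Otherwise there is $n$ such that, for each integer $r$, these graphs are covered by $n+1$ families that are $2r$-disjoint and have a common bound on the mesh. If $N$ is large, the $r$-neighborhoods of the members of one family are disjoint and have at most $N/2$ vertices each. So that family covers at most $(1+\eta)^{-r}N$ vertices. This is impossible once $(1+\eta)^r>n+1$.
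\end{proof}

\begin{Prop}\label{Forest}
Suppose $p\ge1$ is an integer and $H$ is a finite graph in which every set $W$ spans at most $(1+\frac1{9p})|W|$ edges. Then there is a set $M$ of edges, at mutual distances at least $p$ in $H$, whose removal leaves a forest.
\end{Prop}
\begin{proof}
Use induction on the number $v$ of vertices. A vertex of degree at most $1$ can be deleted. A component that is a cycle can also be deleted, after putting one of its edges in $M$.

Otherwise suppress the vertices of degree $2$. This turns the $e\ge v$ edges of $H$ into $e'$ arcs joining $v'\le2e'/3$ vertices. Hence $e'\le3(e'-v')=3(e-v)\le e/(3p)$, and some arc has at least $3p\ge2p+1$ edges. Delete its interior, apply the inductive assumption, and add to $M$ an edge of the arc that is at least $p$ steps from both of its ends. A path between two old edges of $M$ that uses the arc has length at least $p$.
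\end{proof}

\begin{Thm}\label{Circle}
$S^1$ is a Lipschitz extensor of all sparse expanders with one constant.
\end{Thm}
\begin{proof}
Let $\Theta$ be a sparse expander with $N$ vertices and let $f\colon A\to S^1$ be $\lambda$-Lipschitz. We may assume that $\lambda$ is below a small absolute constant. Extend $f$ to a $\lambda$-Lipschitz $F\colon\Theta\to[-1,1]^2$. Let $z$ be a point whose coordinates are medians of the coordinates of $F$. Put
$$U=\{\|F-z\|>1/8\},\qquad U^+=\{\|F-z\|>1/16\},\qquad\rho=\frac1{16\lambda}.$$
Then $N(U,\rho)\subset U^+$.

By expansion, at most $(1+\eta)^{-\lfloor\rho\rfloor}N/2$ vertices are farther than $\rho$ from a given set of at least $N/2$ vertices. Apply this to the four sets $\{F_i\le z_i\}$, $\{F_i\ge z_i\}$. We get $|U^+|\le e^{-90p}N$ for an integer $p$ with $c/\lambda\le p\le\rho$, where $c>0$ is absolute. So the subgraph $H$ spanned by $U^+$ satisfies the hypothesis of \ref{Forest}. Let $M$ be the resulting set of edges, and let $M'$ consist of those that have an end in $U$. A path in $\Theta$ of length less than $p$ starting on an edge of $M'$ stays in $H$. Hence the edges of $M'$ are at mutual distances at least $p$ in $\Theta$. We now extend $f$ in three steps.

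First extend it over $\Theta\setminus U$. If $\|z\|\ge5/8$, then $\|F\|\ge1/2$ on that set and we use $F/\|F\|$. If $\|z\|<5/8$, that set is at distance at least $\frac1{4\lambda}$ from $A$ and we use a constant. In both cases the extension is $8\lambda$-Lipschitz.

Next extend over the ends of the edges of $M'$. By \ref{Paste}(a) and (c) the set of these ends has $\E_1(32\lambda,\lambda_1)$ with $\lambda_1=\max(128,4/c)\lambda$. By \ref{Paste}(b) we get a $\lambda_1$-Lipschitz extension. Call its domain $A_1$.

Finally, the edges of $\Theta$ that have an end in $U$ and are not in $M$ lie in $H$, so together with the vertices of $U$ they form a forest. On each of its trees our map is $\lambda_1$-Lipschitz, where defined, for the path metric of that tree. Extend it over each tree with Lipschitz constant $C\lambda_1$, where $C$ is the constant for trees. The map is now defined everywhere. Every edge of $\Theta$ either belongs to the forest or has both ends in $A_1$, so the map is $C\lambda_1$-Lipschitz.
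\end{proof}

\section{Small cancellation groups}

Put $\kappa=1/200$. Let $\Theta$ be the disjoint union of finite connected graphs $\Theta_j$ of finite girths $g_j$. A \emph{labelling} by a finite set $S$ assigns a letter of $S\cup S^{-1}$ to each oriented edge, and the inverse letter to its reverse. Paths are assumed not to backtrack. A labelling is \emph{small cancellation} if
\begin{itemize}
\item[a.] different oriented edges with the same origin have different labels, and
\item[b.] no path in $\Theta_j$ of length at least $\kappa g_j$ has the same label as another path in $\Theta$.
\end{itemize}

Such labellings were constructed by Osajda \cite{Os}. We need them to be computable, so we give an inductive form of his argument.

\begin{Prop}\label{Label}
There is a finite set $S$ with the following property. If $\Theta_1,\dots,\Theta_n$ are sparse expanders with $g_{j+1}\ge g_j+200$, then every small cancellation labelling of $\Theta_1,\dots,\Theta_{n-1}$ by $S$ extends to one of $\Theta_1,\dots,\Theta_n$.
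\end{Prop}
\begin{proof}
Put $k_j=\lceil\kappa g_j\rceil$, so $k_1<\dots<k_n<g_n$. Put $\Delta=1100$, $H=100^{200}\Delta$ and $\Lambda=2|S|$. There are at most $H^{k_j}$ paths of length $k_j$ in $\Theta_j$, and each edge of $\Theta_n$ lies on at most $(2\Delta)^k$ paths of length $k$. Label the edges of $\Theta_n$ independently and uniformly. Consider three kinds of bad events.
\begin{itemize}
\item[i.] Two given edges with a common origin get the same label. The probability is $1/\Lambda$.
\item[ii.] A given path of length $k_j$, $j<n$, gets the label of a path in $\Theta_j$. The probability is at most $(H/\Lambda)^{k_j}$.
\item[iii.] Two given paths of length $k_n$, whose $i$-th edges are different unoriented edges for every $i$, get the same label. Each edge occurs in at most two of these $k_n$ equations, so at least half of the equations are independent. The probability is at most $\Lambda^{-k_n/2}$.
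\end{itemize}
Once (a) holds, two paths with equal labels and a common $i$-th edge coincide. So it suffices to avoid all bad events.

If an event $B$ depends on $l$ edges, put $x_B=2^l\Pr(B)$. The sum of $x_B$ over the events involving a fixed edge is at most
$$8\Delta/\Lambda+\sum_{k\ge1}(4\Delta H/\Lambda)^k+(8\Delta H/\sqrt\Lambda)^{k_n},$$
which is at most $1/2$ if $\Lambda$ exceeds an absolute constant. Then the product of $1-x_{B'}$ over the events $B'$ sharing an edge with $B$ is at least $2^{-l}$, so $\Pr(B)\le x_B\prod(1-x_{B'})$. By the Lov\'asz Local Lemma \cite[Chapter 5]{AS}, all bad events can be avoided.
\end{proof}

For the rest of this section fix a small cancellation labelling of $\Theta$, and assume $\diam(\Theta_j)\le qg_j$ for some $q\ge1$ and all $j$. Put $K=200q+1$. Let $G$ be the group generated by $S$ whose relations are the labels of closed paths in $\Theta$, and let $X$ be its Cayley graph, viewed as a geodesic space with base-point $1$. A \emph{relator} is the image $R$ of a label-preserving map $\Theta_j\to X$, and we write $g(R)=g_j$. We use two known facts \cite[Lemmas 2.15 and 2.4]{GS}.
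\begin{itemize}
\item Label-preserving maps $\Theta_j\to X$ are isometric embeddings with convex images.
\item Every closed path in $X$ bounds a van Kampen diagram whose faces are labelled by simple cycles of $\Theta$, and in which the label of each interior arc is read on two different paths of $\Theta$.
\end{itemize}
Thus the boundary of each face maps to a simple cycle in a relator $R$, and the interior arcs of that face are shorter than $\kappa g(R)$. The next result is a curvature count in the manner of Strebel \cite{St}.

\begin{Prop}\label{Triangle}
Suppose a simple closed edge path $\Delta$ in $X$ consists of three geodesics. Then each point of $\Delta$ lies on a simple cycle $C$ in a relator $R$ such that at most $7\kappa g(R)$ edges of $C$ are not in $\Delta$.
\end{Prop}
\begin{proof}
A diagram for $\Delta$ as above is a disk, and we may assume it has at least two faces. Erase the vertices of degree $2$. Let $e$ and $i$ be the numbers of exterior and interior arcs of a face. All remaining vertices have degree at least $3$, so Euler's formula gives
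$$\sum_{\text{faces}}(6-2e-i)\ge6.$$
If $e=0$, then $i>200$. If $e\ge2$, then $i\ge2$. If $e=1$ and the exterior arc lies in one side of $\Delta$, then that arc is at most half of the boundary of the face, so $i>100$. None of these faces gives a positive term. Each remaining face has a corner of $\Delta$ inside its exterior arc. There are at most three such faces, and each contributes at most $3$. Consequently every term is at least $-3$, and every face with $e\ge1$ has $i\le7$.
\end{proof}

Fix a spanning tree of $X$ in which the path $\gamma_x\colon[0,|x|]\to X$ from $1$ to each $x\in G$ is a geodesic. If $\gamma_x(t)=\gamma_y(t)$, then $\gamma_x=\gamma_y$ on $[0,t]$. For a relator $R$ put
$$I_x(R)=\{t\mid\gamma_x(t)\in R\}.$$
By convexity this is an interval, possibly empty. A path common to two different relators has two different lifts to $\Theta$. Therefore
\begin{equation}\label{Piece}
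\text{length}\big(I_x(R)\cap I_x(R')\big)<\kappa\min(g(R),g(R'))\quad\text{if }R\ne R'.
\end{equation}

\begin{Prop}\label{Ladder}
Suppose $x,y\in G$, $s>0$ and $d(x,y)\le s$.
\begin{itemize}
\item[a.] If $0\le t\le|x|-Ks$ and $\gamma_x(t)\ne\gamma_y(t)$, then there is a relator $R$ such that $I_x(R)$ contains $t$ and has length at least $g(R)/3$, and $d(t,I_y(R))\le8\kappa g(R)$.
\item[b.] If $[a,b]\subset I_x(R)$, $b\le|x|-Ks$ and $b-a\ge g(R)/10$, then
$$[a+9\kappa g(R),\,b-9\kappa g(R)]\subset I_y(R).$$
\end{itemize}
\end{Prop}
\begin{proof}
(a) The last common point $z$ of $\gamma_x$ and $\gamma_y$ has $|z|<t$. All points of a geodesic from $x$ to $y$ have norm at least $t+(K-1)s$. Let $\sigma$ be a minimal subpath of that geodesic joining $\gamma_x$ to $\gamma_y$. Together with subpaths $\alpha\subset\gamma_x$ and $\beta\subset\gamma_y$ starting at $z$, it forms a simple triangle through $\gamma_x(t)$. Take a cycle $C\subset R$ through $\gamma_x(t)$ as in \ref{Triangle}. Let $l$ be its length and $g=g(R)\le l$.

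If $C$ meets $\sigma$, then $(K-1)s\le\diam(R)\le qg$, so $\sigma$ has length at most $\kappa g$. In any case the lengths of $C\cap\alpha$ and $C\cap\beta$ add up to at least $l-8\kappa g$. The norms of the points of $C$ lie in an interval $J\ni t$ of length $l/2$. The norm embeds $C\cap\alpha$ isometrically in $J\cap I_x(R)$, and $C\cap\beta$ in $J\cap I_y(R)$. So both of these intervals have length at least $l/2-8\kappa g\ge g/3$, and the claim follows.

(b) Put $g=g(R)$. It suffices to show $d(t,I_y(R))\le8\kappa g$ for $t=a+\kappa g$ and for $t=b-\kappa g$. That is clear if $\gamma_x(t)=\gamma_y(t)$. Otherwise let $R'$ be the relator given by (a). The interval $I_x(R')$ extends at least $g(R')/6$ to one side of $t$, and $[a,b]$ extends at least $\kappa g$ to both sides. By \eqref{Piece}, $R'=R$.
\end{proof}

We now single out the points whose geodesics have just made a long passage through $R$. For $\rho>0$ let $Y_R(\rho)$ be the set of $x\in G$ such that $I_x(R)$ has length at least $g(R)/6$ and contains a number $t\ge|x|-\rho$. Clearly $Y_R(\rho)\subset N(R,\rho)$.

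\begin{Prop}\label{Disjoint}
Suppose $R\ne R'$, $g=g(R)\le g(R')$ and $\rho\le\kappa g/K$. If $x\in Y_R(\rho)$ and $y\in Y_{R'}(\rho)$, then $d(x,y)>\kappa g/K$.
\end{Prop}
\begin{proof}
Suppose not. The interval $I_x(R)$ contains $[|x|-g/6,|x|-\kappa g]$. By \ref{Ladder}(b) with $s=\kappa g/K$, the interval $I_y(R)$ contains
$$J=[\,|x|-g/6+9\kappa g,\ |x|-10\kappa g\,].$$
Also $I_y(R')\supset[|y|-g/6,|y|-\kappa g]\supset J$. As $J$ is longer than $\kappa g$, this contradicts \eqref{Piece}.
\end{proof}

Away from these sets, annuli are one-dimensional. Put $B=2K+q+5$.

\begin{Prop}\label{Annulus}
Suppose the norms of the points of $W\subset G$ lie in an interval of length $s>0$, and $W$ misses $Y_R((K+2)s)$ whenever $g(R)>s$. Then there are three $s/6$-disjoint families of subsets of $W$, of mesh at most $Bs$, such that each point of $W$ is covered by at least two of them.
\end{Prop}
\begin{proof}
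Put $t=\min_{x\in W}|x|-(K+1)s$. If $t<0$, take $\{W\}$ three times. So let $t\ge0$. For all $x\in W$ we have $|x|-(K+2)s\le t\le|x|-(K+1)s$.

Call $R$ a \emph{lower} relator of $x$ if $[t-g(R)/6,t]\subset I_x(R)$, and an \emph{upper} relator of $x$ if $[t,t+g(R)/6]\subset I_x(R)$. In either case $x\in Y_R((K+2)s)$, so $g(R)\le s$ and $t+g(R)/6\le|x|-Ks$. Give each $x\in W$ a \emph{tag}: a lower relator of $x$ if there is one, otherwise an upper relator if there is one, otherwise the point $\gamma_x(t)$. The points with a given tag form a set of diameter at most $(2K+4+q)s$.

\emph{A set $W'\subset W$ of diameter at most $s$ carries at most two tags.} Indeed, suppose $R$ and $R'$ are lower relators of $x,y\in W'$ respectively, and $g=g(R)\le g(R')$. By \ref{Ladder}(b), the interval $[t-g/6+9\kappa g,t-9\kappa g]$ lies in $I_y(R)\cap I_y(R')$, so $R=R'$ by \eqref{Piece}. In the same way the points of $W'$ have at most one upper relator among them. It remains to consider the case where some $x\in W'$ has neither kind. Then \ref{Ladder}(a) gives $\gamma_y(t)=\gamma_x(t)$ for all $y\in W'$. So these geodesics agree on $[0,t]$, and no point of $W'$ has a lower relator. The only possible tags are $\gamma_x(t)$ and one upper relator.

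Order the tags linearly and put $h=s/6$. For $0\le i\le3$ let $\tau_i(x)$ be the least tag carried by $W\cap N(x,ih)$. The sequence $\tau_0(x)\ge\dots\ge\tau_3(x)$ drops at most once. For $i=1,2,3$ let $\UUU_i$ consist of the sets $\{x\in W\mid\tau_{i-1}(x)=\tau_i(x)=\tau\}$, one for each tag $\tau$. Each point is covered by at least two of these families, and their mesh is at most $Bs$. If $x$ and $y$ are covered by $\UUU_i$ and $d(x,y)\le h$, then $\tau_i(x)\le\tau_{i-1}(y)=\tau_i(y)$. By symmetry $\tau_i(x)=\tau_i(y)$, so $\UUU_i$ is $h$-disjoint.
\end{proof}

The annuli are assembled by the Kolmogorov-Ostrand trick, as in the Hurewicz theorem of \cite{BDLM}. Put $\rho_0=6(B+1)(K+2)$ and $B'=(6B+2)(B+1)$.

\begin{Cor}\label{Three}
Let $s>0$ and let $Z$ be the set of points of $G$ that lie in no $Y_R(\rho_0s)$ with $g(R)>s$. Then $Z$ is covered by three $s/6$-disjoint families of mesh at most $B's$.
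\end{Cor}
\begin{proof}
Put $h=s/6$, $s'=6(B+1)s$ and $W_k=\{x\in Z\mid ks\le|x|<(k+1)s\}$. Apply \ref{Annulus} to $W_k$, with parameter $s$ for even $k$ and with parameter $s'$ for odd $k$. For $i=1,2,3$ let $V_i$ be the union of the members of the $i$-th families, over all $k$. Let $Z_i$ be the set of $x\in Z$ with $|x|\notin[ih,(i+1)h)+3h\Z$. Each point of $Z$ lies in at least two of the $V_i$ and in two of the $Z_i$. So the three sets $V_i\cap Z_i$ cover $Z$, and it suffices to bound their $h$-components.

The norms along an $h$-chain in $V_i\cap Z_i$ lie in an interval of length $2h$. So the chain meets at most one even and one odd $W_k$. While it is in the even one, it stays in a single member of the $i$-th family. Hence consecutive visits to the odd one are at most $Bs+2h<s'/6$ apart, and all those visits lie in a single member as well. The chain therefore has diameter at most $Bs'+2(B+1)s=B's$.
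\end{proof}

\begin{Thm}\label{Group}
Suppose $g_{j+1}/g_j\to\infty$ and $S^2$ is a Lipschitz extensor of all $\Theta_j$ with one constant $C$. Then $S^2$ is a Lipschitz extensor of $G$.
\end{Thm}
\begin{proof}
Put $C_1=\max(64C,400K)$ and $L=C_1\cdot\max(\rho_0,512B')$. Let $f\colon A\to S^2$ be $\lambda$-Lipschitz, $A\subset G$. We may assume $\lambda$ is so small that at most one $g_j$ lies in $(\frac1{L^2\lambda},\frac1\lambda]$. Then for $s=\frac1{L\lambda}$ or for $s=\frac1{L^2\lambda}$ no $g_j$ lies in $(s,Ls]$. Fix that $s$. Let $Z$ be as in \ref{Three} and $Y=G\setminus Z$.

The set $Y$ is the union of the sets $Y_R(\rho_0s)$ with $g(R)>Ls$. By \ref{Disjoint} they form a $\kappa Ls/K$-disjoint family. Since $32C\lambda\rho_0s\le1$, each of them has $\E_2(4\lambda,64C\lambda)$ by \ref{Paste}(d). Hence $Y$ has $\E_2(4\lambda,\lambda_1)$ with $\lambda_1=C_1/(Ls)$. By \ref{Paste}(b), $f$ has a $\lambda_1$-Lipschitz extension over $A\cup Y$.

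Since $512B'\lambda_1s\le1$, Corollaries \ref{Three} and \ref{Colors} (with $r=s/6$) show that $Z$ has $\E_2(4\lambda_1,96/s)$. Another application of \ref{Paste}(b) gives an extension over $G$ with Lipschitz constant at most $96/s\le96L^2\lambda$.
\end{proof}

\section{Finitely presented groups}

A subgroup is \emph{undistorted} if its inclusion is bi-Lipschitz for the word metrics. Bell and Dranishnikov \cite{BD} showed that HNN extensions preserve finite asymptotic dimension. We need linear control, which we get from an auxiliary homomorphism. The proof uses distance layers, as in \cite{CD}.

\begin{Prop}\label{HNN}
Let $\Gamma=\langle V,t\mid t^{-1}ct=\psi(c),\ c\in C\rangle$ be an HNN extension of a finitely generated group $V$, with generators those of $V$ and $t$. Suppose $\pi\colon\Gamma\to Q$ is a $1$-Lipschitz homomorphism to a finitely generated group, $L\ge1$, and $|c|_V\le L|\pi(c)|_Q$ for all $c\in C\cup\psi(C)$.
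\begin{itemize}
\item[a.] $V$ is undistorted in $\Gamma$.
\item[b.] Suppose $r\ge1$, $U\subset Q$ and $\diam(U)\le\beta r$. Put $W=\pi^{-1}(N(U,r))$. Then $\pi^{-1}(U)$ is covered by two $r$-disjoint families, each member of which lies in the $(L(\beta+2)+2)r$-neighborhood of a set of the form $gV\cap W$.
\end{itemize}
\end{Prop}
\begin{proof}
The Cayley graph of $\Gamma$ maps onto the Bass-Serre tree, whose vertices are the cosets $gV$. The edges lying over one edge of the tree join a coset $gC$ to the coset $gt\psi(C)$. Call these two cosets the \emph{gates} of that edge.

(a) A path of length $l$ that leaves $V$ at its first step and first returns at its last step does so through the same gate. Its ends differ by some $c\in C\cup\psi(C)$ with $|\pi(c)|_Q\le l$. So it can be replaced by a path in $V$ of length at most $Ll$.

(b) Each gate meets $W$ in a set of diameter at most $\delta=L(\beta+2)r$. Take the subgraph of the Cayley graph spanned by $W$, and join any two of its points lying in a common gate by an extra edge whose length is their distance. Let $d'$ be the resulting path metric. Then $d'\ge d$, with equality for points of $\pi^{-1}(U)$ at distance at most $r$. Pick a point $o$ in each component of this graph, and put $h(x)=d'(o,x)$ on that component. Take the $r$-components of the sets $\{x\in\pi^{-1}(U)\mid kr\le h(x)<(k+1)r\}$ and sort them by the parity of $k$. This gives two $r$-disjoint families.

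Let $\Xi$ be one such $r$-component. Joining its $r$-close points by geodesics, we get a connected subgraph $\Xi^+$ with vertices in $W$, on which $h\ge(k-1)r$. Its image in the tree is a subtree. Let $gV$ be the vertex of that subtree nearest to $oV$. Suppose $x\in\Xi\setminus gV$. The first edge on the way from $gV$ to $xV$ separates $xV$ from $oV$. Its gate in $gV$ therefore contains a point $p$ of $\Xi^+$ and a point $p'$ of a $d'$-geodesic from $o$ to $x$. Now $h(p')\ge h(p)-\delta\ge(k-1)r-\delta$, so $d(x,p')\le h(x)-h(p')\le\delta+2r$.
\end{proof}

\begin{Thm}\label{Higman}
Suppose $G$ is a finitely generated recursively presented group and $S^m$ is a Lipschitz extensor of $G$. Then $G$ is an undistorted subgroup of a finitely presented group $P$ that has $S^{12m+11}$ as a Lipschitz extensor.
\end{Thm}
\begin{proof}
By a theorem of Ol'shanskii \cite{Ol}, $G$ is an undistorted subgroup of some finitely presented group $H$. We have no control over the dimension of $H$, and use it only to build another group. Choose a finite generating set of $H$ containing a generating set $S$ of $G$. Let $F$ be the free group on it, and write $u\mapsto\bar u$ for the map $F\to H$. The Mihailova subgroup
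$$M=\{(u,v)\in F\times F\mid\bar u=\bar v\}$$
is generated by the pairs $(x,x)$ with $x$ a generator and the pairs $(w,1)$ with $w$ a defining relator of $H$. Hence
$$\Gamma=\langle F\times F,\ s\mid s^{-1}cs=c,\ c\in M\rangle$$
is finitely presented. Let $D\subset\Gamma$ be generated by $a_x=(x,1)$ and $b_x=s^{-1}a_xs$ for $x\in S$.

There is a homomorphism $\Gamma\to(H\times H)\rtimes\Z/2$ sending $(u,v)$ to $(\bar u,\bar v)$ and $s$ to the involution that swaps the factors. It sends $a_x$ to $(x,1)$ and $b_x$ to $(1,x)$. Its first coordinate on $D$ is thus a homomorphism $\varphi\colon D\to G$ with $\varphi(a_x)=x$ and $\varphi(b_x)=1$. Since $G$ is undistorted in $H$, there is $L$ such that
\begin{equation}\label{Phi}
|\varphi(c)|_G\le L|c|_\Gamma\quad\text{for all }c\in D.
\end{equation}

Now apply Higman's rope trick \cite[Lemma IV.7.6]{LyS}: put
$$P=\langle\Gamma\times G,\ t\mid t^{-1}(c,1)t=(c,\varphi(c)),\ c\in D\rangle.$$
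This group is defined by the relations of $\Gamma$, the commutation of $S$ with the generators of $\Gamma$, and the relations $t^{-1}a_xt=a_xx$ and $t^{-1}b_xt=b_x$. Indeed, if a word $w$ in $S$ is trivial in $G$, then $(w,1)\in M$, so $w(a)=w(b)$ in $\Gamma$. Conjugation by $t$ gives $w(a)w=w(b)$, hence $w=1$. So $P$ is finitely presented.

Let $r\ge1$. A product of two trees has Assouad-Nagata dimension at most $2$ \cite{LS}. So $F\times F$ is covered by three $r$-disjoint families of mesh at most $\beta r$, with $\beta$ independent of $r$. Apply \ref{HNN} to the retraction $\Gamma\to F\times F$ that kills $s$. Here the sets $gV\cap W$ have diameter at most $(\beta+2)r$. Thus $\Gamma$ is covered by six $r$-disjoint families of mesh at most $\beta'r$, with $\beta'$ independent of $r$.

By \eqref{Phi}, \ref{HNN} also applies to the retraction $P\to\Gamma$ that kills $G$ and $t$. It shows that $\Gamma\times G$, and hence $G$, is undistorted in $P$. This time each set $gV\cap W$ lies in the $(\beta'+2)r$-neighborhood of a left coset of $G$. So $P$ is covered by twelve $r$-disjoint families, each member of which is within a fixed multiple of $r$ of such a coset. The cosets are mutually isometric and bi-Lipschitz equivalent to $G$. Corollary \ref{Colors} completes the proof.
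\end{proof}

\section{Dimension of Higson coronas}

\begin{proof}[Proof of Theorem \ref{Main}]
In each case it suffices to show that $S^m$ is a Lipschitz extensor and that $X$ contains uniformly bi-Lipschitz copies of arbitrarily large sparse expanders. Then \ref{Corona} gives the upper bounds and \ref{Infinite} gives $\asdim_{AN}(X)\ge\asdim(X)=\infty$. For the lower bounds we use that both coronas of a closed subspace embed in those of the space (\cite[Corollary 2.6]{DS}, \cite{DKU}). By \ref{DSThm} and its analog for $\nu$, both coronas have dimension $m$ for $\Z^m$, and dimension $2$ for a closed hyperbolic surface group.

(a) Take sparse expanders $\Theta_j$ of increasing size, and identify one vertex of $\Theta_j$ with the point $(j,0,\dots,0)$ of the grid $\Z^m$. The grid and all $\Theta_j$ are isometrically embedded in the resulting graph $X$. By \ref{Colors}, \ref{Circle} and \ref{Add}, $S^m$ is a Lipschitz extensor of all of them with one constant $C$. A $\lambda$-Lipschitz map from a subset of $X$ to $S^m$ extends over the grid with constant $4C\lambda$ by \ref{Paste}(b). Then extend it over each $\Theta_j$ separately. The result is $4C^2\lambda$-Lipschitz on every edge, hence on $X$.

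(b) Using \ref{Exist} and \ref{Label}, choose inductively sparse expanders $\Theta_j$, $j\ge1$, with $g_{j+1}\ge jg_j+200$, together with a small cancellation labelling. All the conditions imposed at each step are decidable, so the choices can be made by exhaustive search. Add a cycle $\Theta_0$ of length $204$ labelled by $[a_1,b_1]\cdots[a_{51},b_{51}]$, where the letters are new. Its paths of length $2$ have distinct labels, so the labelling is still small cancellation.

The group $G$ defined by these graphs is recursively presented and contains every $\Theta_j$ isometrically. It has the surface group of genus $51$ as a free factor, which is therefore isometrically embedded too. By \ref{Circle} and \ref{Add}, $S^2$ is a Lipschitz extensor of all $\Theta_j$ with one constant; the single finite graph $\Theta_0$ only affects that constant. By \ref{Group}, $S^2$ is a Lipschitz extensor of $G$.

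(c) Apply \ref{Higman} to $G$.
\end{proof}

We turn to Theorem \ref{NoConn}. In \cite{CDSV} connectedness serves to move a bounded set into an annulus of comparable size. We avoid it by first cutting the set in two.

\begin{Prop}\label{Local}
Suppose $X$ is an unbounded cocompact proper metric space, $X_1\subset X$ is $1$-discrete, and $\dim(\nu_L(X))\le m$. For each $s>0$ there is $c(s)\ge4$ such that every $Y\subset X_1$ with $\lambda\cdot\diam(Y)\le s$ has $\E_m(\lambda,c(s)\lambda)$.
\end{Prop}
\begin{proof}
By \ref{Add} we may assume $m=\dim(\nu_L(X))$. Call $Y$ a \emph{$D$-shell} if there is $z\in X$ with $D/3\le d(y,z)\le D$ for all $y\in Y$. We first prove the statement for $D$-shells with $\lambda D\le s$.

If it fails, then for $k\ge4$ there are $D_k$-shells $Y_k\subset X_1$ and $\lambda_k$-Lipschitz maps $f_k\colon A_k\subset Y_k\to S^m$, with $\lambda_kD_k\le s$, that have no $k\lambda_k$-Lipschitz extension over $Y_k$. Discreteness gives $k\lambda_k<2$, and \ref{Paste}(a) gives $\lambda_kD_k>1/4$. Hence $D_k\to\infty$. Move the centers into a fixed compact set by isometries and pass to a subsequence. Then the $Y_k$ are $1$-discrete subsets of the annuli $\{D_k/4\le|x|\le2D_k\}$, and each $D_k$ is at least $16$ times the previous one.

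Let $\theta$ be a bi-Lipschitz homeomorphism from $S^m$ to the round unit sphere. Put $f'(x)=|x|\cdot\theta(f_k(x))$ for $x\in A_k$. This function is norm-preserving, and it is $(2s\Lip(\theta)+1)$-Lipschitz on each $A_k$. For $x$ and $y$ in different $A_k$ one norm is at least twice the other, so $|f'(x)-f'(y)|\le|x|+|y|\le3d(x,y)$. By \ref{CDSVThm}, $f'$ has a norm-preserving extension $g'$ over $X$ with $|g'(x)-g'(y)|\le a\cdot d(x,y)+b$. On $Y_k$ the map $g'(x)/|x|$ has Lipschitz constant at most $8(a+b)/D_k\le32(a+b)\lambda_k$. Composing it with $\theta^{-1}$ gives a contradiction for large $k$.

A general $Y$ of diameter $D$ is finite. It is the union of two $D$-shells, centered at two points of $Y$ at distance $D$. Extend over one and then over the other, using \ref{Paste}(b) each time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NoConn}]
Let $X_1$ be a maximal $1$-discrete subset of $X$ containing the base-point, and put $n=\asdim_{AN}(X)=\asdim_{AN}(X_1)$. By \ref{Colors} and \ref{Corona}(a), $\dim(\nu_L(X))\le n$. Suppose $\dim(\nu_L(X))\le n-1$. We lower the multiplicity of covers, as in \cite{DS}, \cite{BDHM} and \cite{CDSV}. All constants below are independent of $r\ge1$.

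Cover $X_1$ by $r$-disjoint families $\UUU_0,\dots,\UUU_n$ of mesh at most $Br$, and define $\phi\colon X_1\to[0,1]^{n+1}$ by
$$\phi_i(x)=\max\big(0,\,1-3d(x,\textstyle\bigcup\UUU_i)/r\big).$$
Outside $W=\{\min_i\phi_i>0\}$ it takes values in $\Sigma=\{u\mid\max u_i=1,\ \min u_i=0\}$. The set $\Sigma$ is bi-Lipschitz equivalent to $S^{n-1}$, being a copy of the unit sphere of $\R^{n+1}/\R(1,\dots,1)$ with the norm $\max-\min$. The $r/3$-neighborhoods of the members of $\UUU_0$ cover $W$, are $r/3$-disjoint, and have diameter at most $(B+1)r$. By \ref{Local} and \ref{Paste}(c), (b), the restriction of $\phi$ to $X_1\setminus W$ extends to a $C/r$-Lipschitz map $\psi\colon X_1\to\Sigma$, for some $C\ge3$.

Observe that $\psi_i(x)>0$ implies $\phi_i(x)>0$. So the sets
$$\{x\in X_1\mid\psi_i(x)>0,\ d(x,U)<r/3\},\qquad U\in\UUU_i,\quad0\le i\le n,$$
cover $X_1$, and their mesh is at most $(B+1)r$. Their multiplicity is at most $n$, since at each point some $\psi_i$ vanishes. Their Lebesgue number is at least $r/C$, since at each point some $\psi_i$ equals $1$. Thus $\asdim_{AN}(X_1)\le n-1$ (see \cite[Proposition 1.7]{DS}), a contradiction.
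\end{proof}

\section{Final comments}

The last proof lowers the multiplicity of a cover by one, so it needs a cover of bounded multiplicity to start from. Theorem \ref{Main} shows that no extension property for maps to spheres of the kind considered here can supply one.

Dranishnikov and Smith \cite{DS} proved that $\dim(\nu_L(X\times\R))=\dim(\nu_L(X))+1$. With $G$ as in \ref{Main}(b), the groups $G\times\Z^{m-2}$ therefore have infinite asymptotic dimension and sublinear corona of dimension exactly $m$, for every $m\ge2$. We do not know if the value $m=1$ occurs for a finitely generated group of infinite Assouad-Nagata dimension.

We have not tried to optimize the bound $35$ for finitely presented groups. Our construction also leaves open whether such a group can have a finite classifying space.

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~Spencer, \emph{The probabilistic method}, Wiley.

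\bibitem{BD} G.~Bell and A.~Dranishnikov, \emph{On asymptotic dimension of groups}, Algebr. Geom. Topol. 1 (2001), 57--71.

\bibitem{BDHM} N.~Brodskiy, J.~Dydak, J.~Higes and A.~Mitra, \emph{Assouad-Nagata dimension via Lipschitz extensions}, Israel J. Math. 171 (2009), 405--423. Numbering as in arXiv:math/0601226.

\bibitem{BDLM} N.~Brodskiy, J.~Dydak, M.~Levin and A.~Mitra, \emph{A Hurewicz theorem for the Assouad-Nagata dimension}, J. London Math. Soc. 77 (2008), 741--756.

\bibitem{CDSV} M.~Cencelj, J.~Dydak, J.~Smrekar and A.~Vavpeti\v c, \emph{Sublinear Higson corona and Lipschitz extensions}, Houston J. Math. 37 (2011), 1307--1322. Numbering as in arXiv:math/0608686.

\bibitem{CD} V.~Chepoi and F.~Dragan, \emph{A note on distance approximating trees in graphs}, European J. Combin. 21 (2000), 761--766.

\bibitem{Dr} A.~Dranishnikov, \emph{Asymptotic topology}, Russian Math. Surveys 55 (2000), 1085--1129; arXiv:math/9907192.

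\bibitem{DKU} A.~Dranishnikov, J.~Keesling and V.~Uspenskij, \emph{On the Higson corona of uniformly contractible spaces}, Topology 37 (1998), 791--803.

\bibitem{DS} A.~Dranishnikov and J.~Smith, \emph{On asymptotic Assouad-Nagata dimension}, Topology Appl. 154 (2007), 934--952; arXiv:math/0607143.

\bibitem{GS} D.~Gruber and A.~Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018), 2501--2552; arXiv:1408.4488.

\bibitem{Kr} M.~Krivelevich, \emph{Finding and using expanders in locally sparse graphs}, SIAM J. Discrete Math. 32 (2018), 611--623; arXiv:1704.00465.

\bibitem{LS} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. 2005, no.~58, 3625--3655.

\bibitem{LyS} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

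\bibitem{MN} M.~Mendel and A.~Naor, \emph{Expanders with respect to Hadamard spaces and random graphs}, Duke Math. J. 164 (2015), 1471--1548.

\bibitem{Ol} A.~Yu.~Ol'shanskii, \emph{On subgroup distortion in finitely presented groups}, Sb. Math. 188 (1997), 1617--1664.

\bibitem{Os} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020), 159--191.

\bibitem{Sl} L.~Sledd, \emph{Assouad-Nagata dimension of finitely generated $C'(1/6)$ groups}, arXiv:1909.06646.

\bibitem{St} R.~Strebel, \emph{Small cancellation groups}, appendix to \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Progr. Math. 83, Birkh\"auser, 1990.

\bibitem{Wi} R.~Willett, \emph{Random graphs, weak coarse embeddings, and higher index theory}, arXiv:1404.6456.

\end{thebibliography}
\end{document}
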